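\documentclass{amsart}
\usepackage[top=1in,bottom=1in,left=1.25in,right=1.25in]{geometry}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\newcommand{\F}{\mathbb{F}}

\begin{document}
\title{Five-Cycle Double Covers with a Prescribed Closed Trail}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{sums of cycles, 5-cycle double cover, strong cycle double cover, nowhere-zero flow}
\subjclass[2020]{05C70, 05C38, 05C21}

\begin{abstract}
A subgraph is called \emph{even} when all its degrees are even. We show that for every closed trail in a bridgeless graph there are five even subgraphs, one of them containing the trail, that together cover each edge exactly twice. This proves the 5-cycle double cover conjecture of Celmins and Preissmann, the strong cycle double cover conjecture, and their common strengthening proposed by Hoffmann-Ostenhof. The proof shows by induction that each connected piece of a bridgeless cubic graph can be covered with the same freedom at its boundary as a 3-edge-colorable piece. The induction step combines a parity lemma of Ulyanov and a contraction lemma of Catlin with a new theorem on cycles that do not separate a given set of terminals.
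\end{abstract}
\maketitle

\section{Introduction and Summary}

Let $G=(V,E)$ be a finite loopless graph, possibly with parallel edges. A \emph{cycle} is a connected 2-regular subgraph. An \emph{even subgraph} is a set of edges in which every vertex has even degree, that is, an edge-disjoint union of cycles. We write $\chi(A)$ for the characteristic vector of $A\subseteq E$, and call $y\in\mathbb{N}^E$ a \emph{sum of cycles} when it is a nonnegative integral combination of characteristic vectors of cycles.

Seymour \cite{s} proved that a nonnegative vector $y$ lies in the cone generated by the cycles if and only if
\begin{equation}\label{cut}
y(e)\le \sum_{f\in D-e}y(f)\qquad\text{for every cut $D$ and every $e\in D$.}
\end{equation}
Bhattacharya, Peled and Srinivasan \cite{bps} carried this theorem over to closed alternating trails in 2-colored graphs. They ended with questions of integrality, among them Seymour's conjecture that a vector in the cone with even entries is a sum of cycles. For the constant vector $\mathbf 2$ this is the cycle double cover conjecture. A proof of the latter was announced by OpenAI in July 2026 \cite{oai,oum}; it writes $\mathbf 2$ as a sum of eight even subgraphs. It leaves open two classical strengthenings, each concerning an arbitrary bridgeless graph.

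\textbf{(a)} The \emph{5-cycle double cover conjecture} of Celmins \cite{ce} and Preissmann \cite{pr} says that five even subgraphs suffice. Four do not suffice for the Petersen graph.

\textbf{(b)} The \emph{strong cycle double cover conjecture} (see \cite[Conjecture~1.5.1]{z}) says that any given cycle $C$ belongs to some cycle double cover. In other words, $\mathbf 2-\chi(C)$ is a sum of cycles.

Hoffmann-Ostenhof \cite{ho} conjectured that in a cubic graph (a) and (b) can be achieved together, with $C$ contained in one of the five even subgraphs. Hoffmann-Ostenhof, Zhang and Zhang \cite{hzz} proved this when $G-E(C)$ is connected and $G/E(C)$ has a nowhere-zero 4-flow. Ulyanov \cite{u}, in settling Sabidussi's compatibility conjecture, proved it when every edge has an end on $C$. We prove it in general.

\begin{thm}\label{main}
Let $G$ be a bridgeless graph and let $T$ be a closed trail in $G$. Then $G$ has five even subgraphs such that every edge lies in exactly two of them, and one of them contains all the edges of $T$.
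\end{thm}

In Section~\ref{sec2} we set up the statement that will be proved by induction. A \emph{pole} is a connected piece cut out of a bridgeless cubic graph, and its \emph{terminals} are the vertices at which edges were cut. A \emph{model} of a pole is an auxiliary graph whose nowhere-zero 4-flows describe boundary conditions under which the pole can be covered. We show that a model can be assembled from models of smaller poles whenever there is a \emph{reducing cycle}. Roughly speaking, this is a cycle that comes close to two terminals, passes through at most one, and does not separate the rest.

In Section~\ref{sec3} we show that a pole has a reducing cycle unless it has a small cut or two terminals within distance two. This is the longest part of the proof, and it involves neither flows nor covers.

In Section~\ref{sec4} we treat the small cuts, conclude that every pole has a model, and deduce Theorem~\ref{main}. We then give consequences for sums of cycles and for short cycle covers. The proof uses neither the cycle double cover theorem nor the 8-flow theorem. The only results that it quotes are those of Menger and Chevalley--Warning.

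The following conventions hold throughout. A graph may have \emph{dangling edges}, which have only one end. For a vertex set $X$, we let $\partial X$ be the set of edges, dangling or not, with exactly one end in $X$. We identify $X$ with the subgraph it induces, and write $X+u$ for $X\cup\{u\}$. A graph of maximum degree at most three is \emph{2-connected} when it has at least two vertices, is connected, and has no bridge (dangling edges are ignored here). Any two vertices of such a graph lie on a common cycle. A \emph{flow} assigns elements of the field $\F_4$ to the edges so that the sum at each vertex is zero. Graphs that carry flows may have loops, which contribute zero to this sum. For a graph $M$, we let $M^+$ be obtained by attaching all dangling edges to one new vertex $z$. Then $M$ and $M^+$ have the same flows.

\section{Poles and Their Models}\label{sec2}

\begin{definition}
A \emph{pole} is a connected loopless graph $K$ in which every vertex has degree three, counting dangling edges, and $\#\partial X\ge2$ for every nonempty $X\subseteq V(K)$. A vertex incident with a dangling edge is a \emph{terminal}.
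\end{definition}

The last condition says that $K^+$ is 2-edge-connected. Every connected set $X$ in a pole is itself a pole, with dangling edges $\partial X$.

We use five \emph{colors}: the elements of $\F_4$ and a symbol $\infty$. A family of sets of colors is \emph{even} when each color lies in an even number of its members. A \emph{labeling} gives each edge a set of two colors so that the labels at each vertex form an even family. In a graph without dangling edges, a labeling is the same thing as a double cover by five even subgraphs.

A \emph{pattern} on a finite set $A$ is a map $t:A\to\F_4-\{0\}$ whose values sum to zero. A \emph{$t$-state} is a family $(P_a:a\in A)$ in which $P_a$ consists of two elements of $\F_4$ with sum $t(a)$. There are two choices for each $P_a$, and they are complementary in $\F_4$. The symmetric difference of the members of a $t$-state has even size and sum zero, so it is $\emptyset$ or $\F_4$. In the first case the state is even, and in the second we call it \emph{odd}. Complementing one member changes the parity of the state.

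\begin{definition}
A pattern $t$ on the dangling edges of a pole $K$ is \emph{free} when every even $t$-state extends to a labeling of $K$. A \emph{model} of $K$ is a graph $M$ with the same dangling edges as $K$ such that
\begin{enumerate}
\item[(i)] $M$ has a nowhere-zero flow;
\item[(ii)] every nowhere-zero flow of $M$ restricts to a free pattern of $K$.
\end{enumerate}
A model need not be cubic or connected.
\end{definition}

A pole with one vertex is its own model. Every permutation of $\F_4$ fixing $0$ is additive, so applying it to a free pattern gives a free pattern.

Suppose that $V(K)$ is partitioned into connected sets $X_1,\dots,X_r$ with models $M_1,\dots,M_r$. We \emph{glue} the models by taking their disjoint union and rejoining the two dangling halves of each edge of $K$ that runs between different parts.

\begin{lemma}\label{glue}
Every nowhere-zero flow $t$ of the glued graph restricts to a free pattern of $K$.
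\end{lemma}
\begin{proof}
Take an even $t$-state on the dangling edges of $K$. Give each edge $e$ between different parts either of the two pairs with sum $t(e)$. This defines a state on each $\partial X_i$. Each edge between parts occurs in two of these states, so the number of parts with an odd state is even.

Since $K$ is connected, any two odd parts are joined by a path in the graph obtained by shrinking the parts. Complementing the labels along this path makes these two parts even and changes no other parity. Thus we can make all parts even. Each state then extends to a labeling of its part, because $t$ is free on $\partial X_i$.
\end{proof}

The glued graph may have no nowhere-zero flow. To obtain one we use a lemma of Catlin \cite{ca}, which rests on the following Kempe switch.

\begin{lemma}\label{kempe}
Let $t$ be a nowhere-zero flow of a graph with exactly four dangling edges. Then the values on these edges lie in a set $\{\alpha,\beta\}$ of two nonzero elements, and there is a nowhere-zero flow whose values on the dangling edges arise by interchanging $\alpha$ and $\beta$ on exactly two of them.
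\end{lemma}
\begin{proof}
Four nonzero elements with sum zero are equal in pairs, which gives $\alpha$ and $\beta$. Reducing modulo the subgroup $\{0,\alpha+\beta\}$ shows that the edges with values in $\{\alpha,\beta\}$ have even degree at every vertex. Hence they contain a trail from one dangling edge to another. Add $\alpha+\beta$ along this trail.
\end{proof}

\begin{lemma}[Catlin]\label{catlin}
Let $C$ be a cycle of length at most four in a graph $H$ without dangling edges. If $H/E(C)$ has a nowhere-zero flow, then so has $H$.
\end{lemma}
\begin{proof}
Extend the given flow to a flow of $H$. If some element of $\F_4$ does not occur on $C$, add it to all edges of $C$. Otherwise $C$ has four edges with distinct values. This happens exactly when the edges outside $C$ contribute sums $\alpha,\beta,\alpha,\beta$ at the consecutive vertices of $C$, with $\alpha,\beta$ distinct and nonzero. In that case apply Lemma~\ref{kempe} to $H-E(C)$, with a dangling edge added at each vertex of $C$. The new sums no longer alternate, so the first argument applies.
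\end{proof}

The next lemma is due in substance to Ulyanov \cite{u}, who needed it for particular patterns. His argument works for all patterns, and we include it.

\begin{lemma}[Ulyanov]\label{balance}
Let $\{1,\dots,n\}$ be the disjoint union of $I_0,\dots,I_r$, and let $t$ be a map that restricts to a pattern on each $I_j$. Then there are $x_0,x_1,\dots,x_n=x_0$ in $\F_4$ and nonzero scalars $\tau_0=1,\tau_1,\dots,\tau_r$ such that, for each $j$, the family $(\{x_{i-1},x_i\}:i\in I_j)$ is an even $(\tau_jt)$-state.
\end{lemma}
\begin{proof}
For $\tau\in\F_4^{r+1}$, put $x_0=0$ and $x_i=x_{i-1}+\tau_jt(i)$, where $i\in I_j$. Then $x_n=0$. Identify $\F_4$ with $\F_2^2$, and let $N(a)=a_1+a_2+a_1a_2\in\F_2$, so that $N(a)=1$ exactly when $a\ne0$. Define
\[
q_j(\tau)=\sum_{i\in I_j}\bigl(N(x_{i-1})+N(x_i)\bigr).
\]
Each $q_j$ is a polynomial over $\F_2$ of degree at most two in the binary coordinates of $\tau$. It vanishes when $\tau_j=0$, and $q_0+\dots+q_r=0$ because the sum telescopes.

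For $S\subseteq\{0,\dots,r\}$, let $n_S$ be the number of common zeros $\tau$ of the $q_j$ whose support is contained in $S$. Then $n_\emptyset=1$. For nonempty $S$, these zeros are determined by $\#S-1$ equations of degree at most two in $2\#S$ variables. The Chevalley--Warning theorem says that polynomials over $\F_2$ whose degrees sum to less than the number of variables have an even number of common zeros. So $n_S$ is even. By inclusion--exclusion, the number of common zeros with all $\tau_j\ne0$ is odd.

Fix such a zero. The family belonging to $I_j$ is a $(\tau_jt)$-state. If it were odd, we would have $q_j(\tau)=\sum_{a\in\F_4}N(a)=1$. Hence it is even. Finally, divide all $x_i$ and all $\tau_j$ by $\tau_0$.
\end{proof}

\begin{lemma}\label{around}
Let $D$ be a cycle in a loopless cubic graph $H$, which may have dangling edges. Let $Y_1,\dots,Y_r$ be some of the components of $H-V(D)$. Suppose that each $Y_j$ is a pole with a model, and that all edges of $\partial Y_j$ end on $D$. Let $A$ consist of the edges of $\partial V(D)$ that lie in no $\partial Y_j$, and let $t$ be a pattern on $A$. Then the edges incident with $D,Y_1,\dots,Y_r$ can be labeled so that
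\begin{enumerate}
\item[(i)] the labels form an even family at each vertex of $D,Y_1,\dots,Y_r$;
\item[(ii)] the label of every edge of $D$ contains $\infty$;
\item[(iii)] the labels on $A$ form an even $t$-state.
\end{enumerate}
Moreover, for one edge $e\in A$ we may prescribe which of the two pairs with sum $t(e)$ is used.
\end{lemma}
\begin{proof}
Let $v_1,\dots,v_n$ be the vertices of $D$ in cyclic order, and let $e_i$ be the edge at $v_i$ that is not on $D$. Partition the indices as follows. The class $I_0$ corresponds to $A$ and carries the pattern $t$. Each $Y_j$ gives a class, carrying a free pattern of $Y_j$. Each chord of $D$ gives a class of two indices, both with value $1$.

Apply Lemma~\ref{balance}. Adding a constant to all $x_i$ preserves its conclusion, and this lets us prescribe the pair at one edge of $A$. Label the edge of $D$ from $v_i$ to $v_{i+1}$ with $\{\infty,x_i\}$, and label $e_i$ with $\{x_{i-1},x_i\}$. A chord receives the same pair from its two ends, since its class is even. The labels on $\partial Y_j$ extend into $Y_j$, since a nonzero multiple of a free pattern is free.
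\end{proof}

\begin{definition}
A cycle $D$ in a pole $K$ is \emph{reducing} when
\begin{enumerate}
\item[(i)] at most one terminal lies on $D$;
\item[(ii)] at least two terminals lie on $D$ or have a neighbor on $D$;
\item[(iii)] all terminals not on $D$ lie in one component of $K-V(D)$.
\end{enumerate}
\end{definition}

\begin{example}
Deleting a vertex from the Petersen graph leaves a hexagon $h_1\dots h_6$ and three terminals $u_1,u_2,u_3$, with $u_i$ adjacent to $h_i$ and $h_{i+3}$. This pole has no nowhere-zero flow. The cycle $u_1h_1h_2h_3h_4$ is reducing, since its deletion leaves the path $u_2h_5h_6u_3$.
\end{example}

\begin{lemma}\label{step}
Let $K$ be a pole such that all poles with fewer vertices have models. Then $K$ has a model in each of the following cases:
\begin{enumerate}
\item[(i)] two distinct terminals are at distance at most two;
\item[(ii)] $K$ has a reducing cycle.
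\end{enumerate}
\end{lemma}
\begin{proof}
(i) Let $P$ be a path of length one or two between the terminals. Glue the single vertices of $P$ to models $M_1,\dots,M_r$ of the components of $K-V(P)$, obtaining $M$. In $M^+$, the path $P$ and the vertex $z$ form a cycle of length at most four. Contracting it leaves, apart from loops, the graphs $M_i^+$ with their added vertices identified. This graph has a nowhere-zero flow. By Lemmas~\ref{catlin} and~\ref{glue}, $M$ is a model of $K$.

(ii) Let $D$ be a reducing cycle, and let $K_0$ be the component of $K-V(D)$ containing the terminals not on $D$. If $D$ contains a terminal, let $S=\{w\}$, and otherwise let $S=\{w,w'\}$, where $w,w'$ denote distinct terminals in $K_0$ with a neighbor on $D$. Glue the single vertices of $S$ to models $M_1,\dots,M_r$ of the components of $K_0-S$, obtaining $M_0$.

Let $A$ consist of the edges between $D$ and $K_0$, together with the dangling edge at $D$ if there is one. Form $M$ from $M_0$ by adding a vertex $q$ incident with exactly the edges of $A$. Then $M$ has the same dangling edges as $K$. The graph $M^+$ contains a cycle $zwq$ or $zwqw'$. As in (i), its contraction has a nowhere-zero flow, and so $M$ has one.

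Now let $t$ be any nowhere-zero flow of $M$, and take an even $t$-state on the dangling edges of $K$. Apply Lemma~\ref{around} to $D$, the components of $K-V(D)$ other than $K_0$, and the restriction of $t$ to $A$. If $D$ has a dangling edge, prescribe the given pair there. The set $\partial K_0$ is the symmetric difference of $A$ and $\partial V(K)$, and both of these carry even states. So the labels on $\partial K_0$ form an even $t$-state. It extends into $K_0$ by Lemma~\ref{glue} applied to $M_0$. Hence $M$ is a model of $K$.
\end{proof}

\begin{remark}
The use of connectivity in Lemma~\ref{glue}, and the use of Catlin's lemma to supply flows, have their counterparts in \cite{hzz}. There one looks for a single even subgraph whose deletion leaves a connected graph and whose contraction has a nowhere-zero 4-flow. A reducing cycle is allowed to cut off parts containing no terminal, because Lemma~\ref{balance} lets us cover such parts with the same five colors.
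\end{remark}

\section{Reducing Cycles in Prime Poles}\label{sec3}

\begin{definition}
A pole $K$ is \emph{prime} when
\begin{enumerate}
\item[(P1)] $K$ is 2-connected;
\item[(P2)] distinct terminals are at distance at least three;
\item[(P3)] $\#\partial X\ge4$ for every connected proper subset $X$ of $V(K)$ that contains a cycle;
\item[(P4)] when equality holds in (P3), no three edges of $\partial X$ lead to the same component of $K-X$.
\end{enumerate}
\end{definition}

\begin{thm}\label{reducing}
Every prime pole has a reducing cycle.
\end{thm}

Fix a prime pole $K$. It has at least two terminals and no parallel edges. Each terminal has one dangling edge and two neighbors, and each nonterminal is adjacent to at most one terminal. For a set $X$ of nonterminals, let $T(X)$ be the set of terminals with a neighbor in $X$. We shall find the cycle by shrinking a 2-connected set of nonterminals.

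\begin{definition}
A \emph{frame} is a triple $(Q,R,p)$ such that $Q$ is a 2-connected set of nonterminals, $R$ is a component of $K-Q$, every other component of $K-Q$ is a single terminal, and $p\in Q$ has a neighbor in $R$. The terminals outside $R$ are called \emph{inner}. A vertex of $Q$ is a \emph{port} when it has a neighbor in $R$, and is \emph{marked} when it is adjacent to a terminal.
\end{definition}

We speak of \emph{2-vertices} and \emph{3-vertices} according to the degree in $Q$. Each 2-vertex is a port or a neighbor of an inner terminal, and not both. A port may be marked. For a nonempty proper subset $X$ of $Q$, let $\delta(X)$ be the set of edges between $X$ and $Q-X$, and let $d(X)=\#\delta(X)$. We use the following elementary facts.
\begin{enumerate}
\item[(F1)] We have $d(X)\ge2$. Hence, if $d(X)\le3$, both $X$ and $Q-X$ are connected. If $X$ is a tree, it contains exactly $d(X)-2$ of the 3-vertices.
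\item[(F2)] Each of $d(X\cap Y)+d(X\cup Y)$ and $d(X-Y)+d(Y-X)$ is at most $d(X)+d(Y)$.
\item[(F3)] A 2-connected graph stays 2-connected when one side of a cut of size two is replaced by a path in that side joining the two cut edges. If $\Gamma$ is a 2-connected subgraph of $Q$ and $F$ is a component of $Q-V(\Gamma)$, then $Q-F$ is 2-connected.
\item[(F4)] Suppose that $F\subseteq Q$ is connected and contains a port, and that $Q-F$ is 2-connected. Then $(Q-F,\,R\cup F\cup T(F),\,p')$ is a frame whenever $p'\in Q-F$ is a port or has a neighbor in $F$. Its inner terminals are the old inner terminals outside $T(F)$.
\end{enumerate}

A subset of $Q$ \emph{encloses} an inner terminal when it contains both of its neighbors.

\begin{definition}
A \emph{pocket} of an inner terminal $u$ is a set $B\subseteq Q-p$ whose marked vertices are exactly the two neighbors of $u$. It is a \emph{$k$-pocket} when $d(B)=k$, and it is \emph{round} when $B+u$ is 2-connected. A frame is \emph{sound} when $\#T(Q)\ge2$ and it has no 2-pocket.
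\end{definition}

\begin{lemma}\label{pocket}
The following hold in every frame.
\begin{enumerate}
\item[(i)] A $k$-pocket with $k\le3$ contains at least $4-k$ unmarked ports.
\item[(ii)] If $Z$ encloses $u$ and $d(Z)=2$, then some $Z'\subseteq Z$ encloses $u$, has $d(Z')=2$, and is such that $Z'+u$ is 2-connected.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Let $B$ be a $k$-pocket of $u$ with $m$ ports; they are all unmarked. The set $B+u$ is connected, contains a cycle and exactly one terminal, and has $\#\partial(B+u)=k+m+1$. By (P3) this number is at least four. If it were four, exactly three edges would join $B+u$ to the rest of $K$. By (P1) they would lead to the same component, contrary to (P4). So $k+m\ge4$.

(ii) Take $Z'\subseteq Z$ minimal subject to enclosing $u$ and having $d(Z')=2$. It is connected, so $u$ lies on a cycle of $Z'+u$. A bridge of $Z'+u$ would split $Z'$ into sets $Z_1,Z_2$, where $Z_1$ encloses $u$ and $d(Z_1)+d(Z_2)=4$. Then $d(Z_1)=2$, contrary to minimality.
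\end{proof}

The extremal choice in the next proof is the usual one for non-separating cycles, as in Thomassen and Toft \cite{tt}.

\begin{lemma}\label{exists}
A sound frame exists.
\end{lemma}
\begin{proof}
The graph $H$ induced by the nonterminals has minimum degree at least two. Delete its bridges, and call a resulting component an \emph{end piece} when it is incident with at most one bridge of $H$. End pieces exist and are 2-connected. If $Q$ is an end piece, then every component of $H-Q$ contains an end piece of $H$.

Choose an end piece $Q$ and a component $R$ of $K-Q$ with $\#R$ as large as possible. If another component of $K-Q$ contained a nonterminal, it would contain an end piece $Q'$. Then $Q\cup R$ would lie in one component of $K-Q'$, contradicting the choice. Since terminals are nonadjacent, $(Q,R,p)$ is a frame for any port $p$.

At most one 2-vertex of $Q$ is unmarked, so there is no 2-pocket by Lemma~\ref{pocket}(i). If $\#T(Q)\le1$, then $\#\partial Q\le3$, contrary to (P3).
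\end{proof}

\emph{For the rest of the section we assume that $K$ has no reducing cycle, and we fix a sound frame $(Q,R,p)$ with $\#Q$ minimum.} Note that $d(B)\ge3$ for every pocket $B$.

\begin{lemma}\label{enclose}
\begin{enumerate}
\item[(i)] There are at least two inner terminals.
\item[(ii)] No $Z\subseteq Q-p$ with $d(Z)=2$ encloses exactly one inner terminal.
\item[(iii)] No path of 2-vertices in $Q-p$ encloses an inner terminal.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) If there is no inner terminal, a cycle of $Q$ through neighbors of two distinct terminals is reducing. If $u$ is the only inner terminal, a cycle of $Q+u$ through $u$ and a neighbor of another terminal is reducing.

(ii) Suppose that $Z$ encloses only $u$. By Lemma~\ref{pocket}(ii) we may assume that $Z+u$ is 2-connected. As $Z$ is not a pocket, it contains a neighbor of a terminal other than $u$. Let $D$ be a cycle of $Z+u$ through this vertex and $u$. The set $R\cup(Q-Z)$ is connected and disjoint from $D$. Every terminal other than $u$ lies in it or has a neighbor in it. So $D$ is reducing.

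(iii) A shortest such path would violate (ii).
\end{proof}

The set $Q-p$ encloses all inner terminals and has $d(Q-p)=2$. By (F1) and Lemma~\ref{enclose} it contains a cycle, and so $Q$ has 3-vertices. A \emph{thread} is a path in $Q$ whose ends are 3-vertices and whose internal vertices are 2-vertices. Every 2-vertex is internal to exactly one thread.

A thread is \emph{removable} when its interior $I$ contains a port, $p\notin I$, and $Q-I$ is 2-connected. A set \emph{blocks} a thread when it contains exactly one end of the thread and no internal vertex.

\begin{lemma}\label{block}
Every removable thread is blocked by a round 3-pocket.
\end{lemma}
\begin{proof}
Let $I$ be the interior of the thread. Apply (F4) with $F=I$ and $p'=p$. By Lemma~\ref{enclose}(i) and (iii), $\#T(Q-I)\ge2$. The new frame is smaller, so it has a 2-pocket $B$ of some terminal $u$. By Lemma~\ref{pocket}(ii) we may take $B$ round.

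In the original frame $B$ is again a pocket of $u$. If it contains neither end of the thread, then $d(B)=2$, which is impossible. If it contains both, then $d(B\cup I)=2$, and $B\cup I$ encloses only $u$ by Lemma~\ref{enclose}(iii). This contradicts Lemma~\ref{enclose}(ii). So $B$ contains exactly one end, and $d(B)=3$.
\end{proof}

\begin{lemma}\label{atom}
Let $k\in\{2,3\}$, and let $X\subseteq Q-p$ be minimal subject to containing a cycle and having $d(X)\le k$. Then $X$ is 2-connected, and each port in $X$ is internal to a removable thread contained in $X$.
\end{lemma}
\begin{proof}
The set $X$ is connected. A bridge would split it into sets $X_1,X_2$ with $d(X_1)+d(X_2)=d(X)+2$. Both would have $d(X_i)\le k$, and one would contain a cycle. So $X$ is 2-connected. It follows that the thread through a port of $X$ lies in $X$. Let $I$ be its interior. Both $X-I$ and $Q-I$ are connected.

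Suppose that $g$ is a bridge of $Q-I$. It is not a bridge of $Q$, so it separates the two ends of the thread. Hence $g$ is an edge of $X-I$. The connected set $Q-X$ then lies on one side of $g$. The other side $S$ is contained in $X-I$, has $d(S)=2$, and contains a 3-vertex. By (F1) it contains a cycle, contrary to the minimality of $X$.
\end{proof}

\begin{lemma}\label{spine}
Suppose that $u$ has a 3-pocket. Then there is a path $S_u$ between the two neighbors of $u$ that lies in every 3-pocket of $u$, contains a port, and contains exactly one 3-vertex.
\end{lemma}
\begin{proof}
Let $S$ be a minimal 3-pocket of $u$, and let $B$ be any 3-pocket. If $B$ is a pocket of $u$, then so are $S\cap B$ and $S\cup B$. By (F2) we get $d(S\cap B)=3$, and hence $S\subseteq B$. If $B$ is a pocket of another terminal, then $S-B$ and $B-S$ are pockets. By (F2) we get $d(S-B)=3$, and hence $S\cap B=\emptyset$. Thus no 3-pocket blocks a thread contained in $S$. By Lemma~\ref{block}, no such thread is removable.

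Suppose that $S$ contains a cycle, and choose $X\subseteq S$ as in Lemma~\ref{atom} with $k=3$. Then $X$ contains no port, so all its 2-vertices are neighbors of $u$. By Lemma~\ref{pocket}(i) it does not contain both neighbors. Hence $\#\partial X\le d(X)+1\le4$. By (P3) equality holds, so three edges of $\partial X$ lead to the connected set $Q-X$. This contradicts (P4).

So $S$ is a tree, and it has exactly one 3-vertex by (F1). Let $S_u$ be the path in $S$ between the neighbors of $u$. It passes through the 3-vertex by Lemma~\ref{enclose}(iii). It is therefore a 3-pocket, and it contains a port by Lemma~\ref{pocket}(i).
\end{proof}

Let $v_u$ be the 3-vertex of $S_u$. The two subpaths of $S_u$ from $v_u$ to the neighbors of $u$ are its \emph{arms}. Fix an arm containing a port, and let $P_u$ be the thread containing that arm.

Let $B$ be a 3-pocket of $u$. Every $X$ with $S_u\subseteq X\subseteq B$ is a pocket, so $d(X)\ge3$. By Menger's theorem there are three edge-disjoint paths from $S_u$ to $Q-B$. They start at $v_u$ and at the two ends of $S_u$. Adding the arms, we obtain three paths that start at $v_u$, run inside $B$, and finish with the three edges of $\delta(B)$. As all degrees are at most three, they share no vertex of $B$ except $v_u$. We fix these paths and call them the \emph{legs} of $B$. The two legs that begin with an arm are \emph{marked}, and the third is \emph{bare}.

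The next lemma describes how the remaining contradictions will arise. For $F\subseteq Q$, a \emph{plug} is a set $Z\subseteq Q-F$ that is joined to the rest of $Q-F$ by exactly two edges and satisfies $\emptyset\ne T(Z)\subseteq T(F)$.

\begin{lemma}\label{plug}
There is no connected set $F\subseteq Q$ with all of the following properties:
\begin{enumerate}
\item[(i)] $F$ contains a port, $Q-F$ is 2-connected, and $\#T(Q-F)\ge2$;
\item[(ii)] every vertex of $Q-F$ with a neighbor in $F$ lies in a plug, where one exception is allowed if $p\in F$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose that $F$ exists. If $p\notin F$, put $p'=p$. Otherwise let $p'$ be the exceptional vertex, or any vertex of $Q-F$ with a neighbor in $F$ if there is no exception. The frame given by (F4) is smaller, so it has a 2-pocket. Let $B$ be a minimal one.

The terminal of $B$ is not in $T(F)$, so $B$ shares no marked vertex with any plug $Z$. Hence $B-Z$ is a pocket and $Z-B\ne\emptyset$. By (F2) in the new frame, $B-Z$ is a 2-pocket, and so $B\cap Z=\emptyset$. Since also $p'\notin B$, no vertex of $B$ has a neighbor in $F$, and $p\notin B$. Thus $B$ is a 2-pocket of the original frame, a contradiction.
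\end{proof}

\begin{lemma}\label{disjoint}
Round 3-pockets of distinct terminals are disjoint.
\end{lemma}
\begin{proof}
Let $B$ and $B^*$ be intersecting round 3-pockets of distinct terminals $u$ and $w$. Both $B-B^*$ and $B'=B^*-B$ are pockets, so $d(B')=3$ by (F2). Since $B^*$ is round, at least two edges join $B'$ to $B\cap B^*$. Put $Z=B\cup B'$. As $d(Z)\ge2$, exactly two edges join $B$ to $B'$, and $d(Z)=2$.

The legs of $B$ and $B'$ that finish with these two edges form two internally disjoint paths $A,A'$ from $v_u$ to $v_w$. Each of $B,B'$ has one more leg, its \emph{exit leg}, which ends in $Q-Z$. The set $R\cup(Q-Z)$ is connected, and every terminal other than $u,w$ lies in it or has a neighbor in it.

\noindent\textbf{Case (a):} some exit leg is marked. The argument is symmetric in $B$ and $B'$, so say it is that of $B$. The cycle $A\cup A'$ contains one neighbor of $u$. The other neighbor is joined to $Q-Z$ along the exit leg, avoiding the cycle. If the exit leg of $B'$ is marked too, the same holds for $w$, and $A\cup A'$ is reducing. Otherwise $A\cup A'$ contains $S_w$, and replacing $S_w$ by the path of length two through $w$ gives a reducing cycle.

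\noindent\textbf{Case (b):} both exit legs are bare. Then each of $A,A'$ contains an arm of $S_u$ and an arm of $S_w$. We may assume that $A$ contains a port. Let $\Gamma$ be the union of $Q-Z$, the two exit legs, and $A'$. Let $F$ be the component of $Q-V(\Gamma)$ containing the interior of $A$. By (F3), $\Gamma$ and $Q-F$ are 2-connected. Both $u$ and $w$ have a neighbor in $F$ and a neighbor in $Q-F$. The set $Z-F$ is a plug containing every vertex of $Q-F$ with a neighbor in $F$. This contradicts Lemma~\ref{plug}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{reducing}]
Choose $Y\subseteq Q-p$ minimal subject to containing a cycle and having $d(Y)=2$. By Lemma~\ref{atom} it is 2-connected. So the two edges of $\delta(Y)$ meet $Y$ in distinct 3-vertices $y_1,y_2$. Let $U$ be the set of inner terminals $u$ that have a 3-pocket and satisfy $v_u\in Y$. We establish three assertions.

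\smallskip
\noindent(1) \emph{$Y$ contains a port.}

Otherwise all 2-vertices in $Y$ are neighbors of inner terminals. There are at least two of them by (P3), and $Y$ is not a pocket, so $\#T(Y)\ge2$. Apply (F4) with $F=Q-Y$ and $p'=y_1$. The only unmarked ports of the new frame are $y_1$ and $y_2$, and its pockets avoid $y_1$. By Lemma~\ref{pocket}(i) it is sound, contrary to the minimality of $Q$.

\smallskip
\noindent(2) \emph{If a round 3-pocket $B$ of $u$ blocks a thread contained in $Y$, then $u\in U$.}

The set $B\cap Y$ is a nonempty proper subset of $Y$, so at least two edges of $\delta(B)$ lie inside $Y$. Suppose that $v_u\notin Y$. A path can enter $Y$ only at a 3-vertex, so $S_u$ is disjoint from $Y$, and $u$ has no neighbor in $Y$. Since $B+u$ is 2-connected, both edges of $\delta(Y)$ lie inside $B$. Hence $d(B\cup Y)\le1$, which is impossible because $p\notin B\cup Y$.

\smallskip
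\noindent(3) \emph{For each $u\in U$, the thread $P_u$ is contained in $Y$.}

Otherwise $P_u$ starts with an edge of $\delta(Y)$, say $v_u=y_1$. The arm of $S_u$ on $P_u$ meets $Y$ only in $v_u$, and the other arm lies in $Y$. The set $Y\cup S_u$ encloses $u$ and has $d(Y\cup S_u)=2$. It is not a pocket, so $\#T(Y)\ge2$. For $F=Q-Y$, the arm in $Y$ is a plug containing $y_1$. Since $p\in F$, this contradicts Lemma~\ref{plug}, with $y_2$ as the exception.

\smallskip
By (1), (2) and Lemmas~\ref{atom} and~\ref{block}, the set $U$ is nonempty. For $u\in U$, the thread $P_u$ is removable by (3) and Lemma~\ref{atom}. So it is blocked by a round 3-pocket of some $u'\in U$. Here $u'\ne u$, because $S_u$ meets the interior of $P_u$. Iterating, we find distinct $u_1,\dots,u_k\in U$ with $k\ge2$, and round 3-pockets $B_i$ of $u_i$, such that $B_{i+1}$ blocks $P_i=P_{u_i}$. Indices are taken modulo $k$, and we write $v_i=v_{u_i}$.

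The sets $B_i$ are pairwise disjoint by Lemma~\ref{disjoint}. Thus $P_i$ runs from $v_i$ to a vertex of $B_{i+1}$, and its last edge lies in $\delta(B_{i+1})$. Let $L_{i+1}$ be the leg of $B_{i+1}$ that finishes with this edge.

\noindent\textbf{Case (a):} some $L_{i+1}$ is marked. Let $I$ be the interior of $P_i$. The graph $Q-I$ is 2-connected, and exactly two of its edges leave $B_{i+1}$. Obtain $\Gamma$ from $Q-I$ by replacing $B_{i+1}$ with its two legs other than $L_{i+1}$. Let $F$ be the component of $Q-V(\Gamma)$ containing $I$. Then $F\subseteq I\cup B_{i+1}$, and $Q-F$ is 2-connected by (F3).

The set $F$ contains a port, the neighbor of $u_i$ on $P_i$, and the neighbor of $u_{i+1}$ on $L_{i+1}$. The other neighbors of these two terminals lie on $\Gamma$. A vertex of $Q-F$ with a neighbor in $F$ either lies in the plug $B_{i+1}-F$ or equals $v_i$. The arm of $S_{u_i}$ not on $P_i$ is a plug containing $v_i$. This contradicts Lemma~\ref{plug}.

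\noindent\textbf{Case (b):} every $L_i$ is bare. Each $B_j$ is connected and contains a 3-vertex, so every component of its intersection with a thread contains an end of the thread. Hence $P_i$ meets $B_i$ in an initial segment, meets $B_{i+1}$ only in its last vertex, and misses all other $B_j$. In particular the threads $P_i$ are distinct. Together with the legs $L_i$ they form a cycle $\Gamma$ in $Q-p$, which crosses each $B_i$ along the bare leg and one marked leg. Let $L_i'$ be the other marked leg. Its vertices in $B_i-v_i$ are not on $\Gamma$, and they include a neighbor of $u_i$.

Let $F$ be the component of $Q-V(\Gamma)$ containing $p$. Then $Q-F$ is 2-connected and $u_1,u_2\in T(Q-F)$. Let $y\in Q-F$ have a neighbor in $F$. Then $y$ is a 3-vertex on $\Gamma$, so $y\in B_i$ for some $i$. A path from $y$ through $F$ to $p$ leaves $B_i$ by an edge not on $\Gamma$, and this can only be the last edge of $L_i'$. Therefore $F$ contains all vertices of $L_i'$ in $B_i-v_i$. It follows that $B_i-F$ is a plug containing $y$. This contradicts Lemma~\ref{plug} and completes the proof.
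\end{proof}

\begin{remark}
In the last case each pocket acts as a vertex with one distinguished edge, its bare leg, and $\Gamma$ uses the distinguished edge of every pocket $B_i$. Cycles of this kind appear in the lemma of Giles and Seymour \cite{s}, which was generalized to closed alternating trails in \cite{bps}.
\end{remark}

\section{Double Covers by Five Even Subgraphs}\label{sec4}

It remains to deal with small cuts, which we do by the classical methods of permuting colors and switching Kempe chains.

\begin{thm}\label{model}
Every pole has a model.
\end{thm}
\begin{proof}
Let $K$ be a pole without a model that has as few vertices as possible. It has at least two vertices. By Lemma~\ref{step} it satisfies (P2) and has no reducing cycle. We verify (P1), (P3) and (P4), which will contradict Theorem~\ref{reducing}.

\smallskip
\noindent\textbf{(P1).} If $K$ has a bridge, glue models of its two sides. Take a nowhere-zero flow on each, and multiply one of them by a scalar so that they agree on the bridge. By Lemma~\ref{glue} the glued graph is a model of $K$.

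\smallskip
For the other two conditions we use the following observation. Let $K'$ be a smaller pole with the same dangling edges as $K$. Suppose that for each labeling of $K'$, some labeling of $K$ agrees with it on the dangling edges. Then a model of $K'$ is a model of $K$. So no such $K'$ exists.

\smallskip
\noindent\textbf{(P3).} Let $X$ be a connected proper subset that contains a cycle and has $\#\partial X\le3$. If $\#\partial X=2$, then by (P1) neither edge of $\partial X$ dangles. Their ends outside $X$ are distinct, since otherwise adding the common end to $X$ would leave only one boundary edge. After adding one of these ends to $X$, we may therefore assume that $\#\partial X=3$.

The pole $X$ has a model and hence a labeling. An even family of three pairs consists of the three 2-subsets of a set of three colors. By permuting colors, we see that every such family on $\partial X$ extends into $X$. Shrinking $X$ to a vertex now gives a pole $K'$ as in the observation.

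\smallskip
\noindent\textbf{(P4).} Let $X$ be connected and contain a cycle, with $\partial X=\{a,b,c,d\}$, and suppose that three of these edges lead to the same component $L$ of $K-X$. By (P1) we have $L=K-X$, and counting degrees gives $\#X\ge4$.

A pattern on $\partial X$ either is constant or splits the four edges into two pairs according to their values. So there are four types of pattern, and whether a pattern is free depends only on its type. The switch in Lemma~\ref{kempe} changes the type. Applying it to a model of $X$, we see that at least two types are free. After renaming the edges, one of the following holds.

\noindent\textbf{Case (a):} every pattern with $t(a)\ne t(b)$ is free. Form $K'$ by replacing $X$ with two adjacent vertices, one incident with $a,b$ and the other with $c,d$. The new edge lies on a cycle through $L$, and contracting it in $(K')^+$ gives a contraction of $K^+$. So $K'$ is a pole.

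\noindent\textbf{Case (b):} every pattern with $t(a)=t(b)$ is free. Form $K'$ by deleting $X$, merging $a$ with $b$ into one edge, and merging $c$ with $d$. It is connected, since $L$ is. Suppose that a nonempty $S\subseteq L$ has at most one boundary edge in $K'$. Let $j$ of the edges $a,b,c,d$ have an end in $S$, and let $g$ be the number of other edges in $\partial S$. Then $g\le1$, with $g=0$ if $j$ is odd. In $K$ we have
\[
\#\partial S=g+j,\qquad \#\partial(S\cup X)=g+4-j .
\]
Both numbers are at least two, so $j=2$. Now $S\cup X$ has at most three boundary edges and is therefore connected. It contains a cycle. It is a proper subset, because at least three of $a,b,c,d$ have an end in $L$. This contradicts (P3). Hence no such $S$ exists; in particular $K'$ has no loop, and it is a pole.

In both cases, a labeling of $K'$ gives an even family of four pairs on $a,b,c,d$. This family uses at most four colors. After a permutation of the colors it is an even $t$-state for some pattern $t$. In Case~(a) the labels of $a$ and $b$ share exactly one color, so $t(a)\ne t(b)$. In Case~(b) they are equal, so $t(a)=t(b)$. Thus the state extends into $X$. Undoing the permutation gives a labeling of $K$, so $K'$ is as in the observation.
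\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Components can be treated separately, so we may assume that $G$ is connected and has an edge. We may also assume that $T$ has an edge, since otherwise we can replace it by any cycle.

Replace each vertex $v$ by a cycle of length $\deg v$, and attach the edges at $v$ to distinct vertices of this cycle. Do this so that, for each passage of $T$ through $v$, the two edges used are attached to consecutive vertices. The resulting graph $G'$ is cubic, connected and bridgeless, and the edges of $T$ lie on a cycle $D$ of $G'$.

Every component of $G'-V(D)$ is a pole, and it has a model by Theorem~\ref{model}. Lemma~\ref{around} with $A=\emptyset$ gives a labeling of $G'$ in which the label of each edge of $D$ contains $\infty$. For each color, the edges whose labels contain it form an even subgraph of $G'$. Contracting the added cycles turns these into the five required even subgraphs of $G$.
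\end{proof}

Theorem~\ref{main} contains conjecture (a) of the introduction. Conjecture (b) is the case $y=\mathbf 2-\chi(C)$ of the following statement.

\begin{cor}\label{sum}
Let $y\in\{0,1,2\}^E$ satisfy \eqref{cut}, and suppose that the edges with $y(e)=1$ are the edges of a closed trail. Then $y$ is the sum of the characteristic vectors of five even subgraphs. In particular, $y$ is a sum of cycles.
\end{cor}
\begin{proof}
By \eqref{cut} the support of $y$ is bridgeless. Apply Theorem~\ref{main} to it, and remove the edges of the trail from an even subgraph that contains them all.
\end{proof}

One closed trail cannot be replaced by two. In the Petersen graph, the vector with value $2$ on a perfect matching and $1$ elsewhere is not a sum of cycles \cite{s}.

Bermond, Jackson and Jaeger \cite{bjj} and Alon and Tarsi \cite{at} showed that the edges of a bridgeless graph can be covered by cycles of total length at most $\frac53\#E$. By a well-known argument, conjecture (a) lowers this constant.

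\begin{cor}
Let $G$ be a bridgeless graph with nonnegative edge lengths of total $\ell$. Then its edges can be covered by four even subgraphs of total length at most $\frac85\ell$.
\end{cor}
\begin{proof}
The five even subgraphs of Theorem~\ref{main} have total length $2\ell$. Discard a longest one.
\end{proof}

We close with two problems that our method does not settle. The first is Seymour's conjecture for even vectors with entries larger than $2$. Lemma~\ref{glue} depends on the two complementary labels available on an edge of weight $2$, whereas an edge of weight $4$ labeled within $\F_4$ has only one. Is there a notion of model that allows such edges? The second is the orientable form of conjecture (a), which would imply Tutte's 5-flow conjecture (see \cite{oum,z}). Is there an analog of Theorem~\ref{model} for oriented covers?

\end{document}
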